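\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\mcal}{\mathcal{M}}
\newcommand{\zcal}{\mathcal{Z}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}

\newtheorem{theo}{{\sc Theorem}}
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title[Effective critical sets]{Volume of effective critical sets for analytic elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

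\begin{abstract}
Let $u$ be a harmonic function in a ball of $\R^n$ whose gradient has doubling index at most $N\geq 1$. Let $\zcal_r$ be its effective critical set at scale $r$, which contains the $r$-neighborhood of the critical set. We prove that
$$\Vol(\zcal_r)\leq C N^2r^2.$$
This replaces the constant $C^{N^2}$ of Naber and Valtorta by the optimal one. The bound holds for the critical or singular sets of all real second order elliptic equations with analytic coefficients, and settles the effective form of a conjecture of F.~H.~Lin for these equations. We also prove the corresponding sharp bound for zero sets of eigensections of analytic Dirac operators.
\end{abstract}

\maketitle

We study the volume of the set on which the gradient of a harmonic function almost vanishes. More generally, let $u$ be a real solution of
\begin{equation}\label{EQ}
\sum g^{ij}\partial_i\partial_ju+\sum b^j\partial_ju+b^0u=0
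\end{equation}
in the ball $B_2\subset\R^n$, $n\geq 2$, where the coefficients are real and $(g^{ij})$ is symmetric and positive definite. Put $F=(u,\nabla u)$. When $b^0=0$ we also allow the choice $F=\nabla u$. The set $\zcal=\{x\in B_1:F(x)=0\}$ is the singular set of $u$ in the first case and the critical set in the second. We measure the growth of $u$ by a number $N\geq1$ such that
\begin{equation}\label{DOUB}
0<\sup_{B_2}|F|\leq e^N\sup_{B_1}|F| .
\end{equation}
For $0<r<1$ and $0<\epsilon\leq 1$, the {\it effective} singular or critical set is
$$\zcal_{r,\epsilon}=\Big\{x\in B_1:\ \sup_{B_r(x)}|F-F(x)|\geq\epsilon|F(x)|\Big\}.$$
It contains all points of $B_1$ at distance less than $r$ from $\zcal$. The effective critical sets of \cite{CNV,NV} consist of points near which $u$ fails to be almost linear at scale $r$. Their $r$-neighborhoods lie in $\zcal_{Cr,\epsilon}$ for suitable fixed $C$ and $\epsilon$.

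Lin \cite{Lin} conjectured that $\hcal^{n-2}(\zcal)\leq CN^2$; see also \cite{LM}. Finiteness of this measure was proved in \cite{HHL,HHHN}. Cheeger, Naber and Valtorta \cite{CNV} introduced the effective sets, and Naber and Valtorta \cite{NV} bounded their volume by
$$C^{N^2}r^2 .$$
The effective form of Lin's conjecture is the assertion that $C^{N^2}$ may be replaced by $CN^2$. Foster \cite{Fo} proved this for harmonic functions in dimension two. In higher dimensions, recent work has dealt with the Hausdorff measure. For harmonic functions, Shen and Zhuge \cite{SZ} obtained $\hcal^{n-2}(\zcal)\leq CN^2\log^2(2+N)$. Foster, Greilhuber, Jiang and Wang \cite{FGJW} then proved the sharp bound $CN^2$, even with each point weighted by the square of the vanishing order, and outlined an extension to analytic metrics. A bound on $\hcal^{n-2}(\zcal)$ does not control the effective sets. For instance, $e^{kx_1}\cos kx_2$ has no critical points, yet every point is effectively critical at scales $r>1/k$. We prove the effective form in all dimensions, as a consequence of a pointwise statement.

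\begin{theo}\label{MAIN}
Suppose that the coefficients of \eqref{EQ} are real analytic, and the equation is elliptic, in a neighborhood of $\overline{B}_2$. There is a constant $C$, depending only on $n$ and the coefficients, with the following property. If $u$ satisfies \eqref{EQ} and \eqref{DOUB}, then for every $t>0$ the inequality
\begin{equation}\label{CARTAN}
|F(y)-F(x)|\leq\big(e^{t|x-y|}-1\big)|F(x)|
\end{equation}
holds for all $y\in B_2$ and all $x\in B_1\setminus\ecal_t$, where $\Vol(\ecal_t)\leq CN^2t^{-2}$. Consequently
\begin{equation}\label{VOL}
\Vol(\zcal_{r,\epsilon})\leq C\epsilon^{-2}N^2r^2,
\qquad
\int_{\zcal}(\ord_xF)^2\,d\hcal^{n-2}(x)\leq CN^2 .
\end{equation}
\end{theo}

In particular, a harmonic function satisfies
$$\big\|\,|\nabla^2u|/|\nabla u|\,\big\|_{L^{2,\infty}(B_1)}\leq C_nN .$$
Thus $\nabla u$ obeys the same weak type estimate as a complex polynomial of degree $N$ in the plane. The second bound in \eqref{VOL}, which for harmonic functions is the theorem of \cite{FGJW}, is the limit of our estimate as $t\to\infty$.

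The proof uses only the first order system satisfied by $F$, and so it applies to Dirac operators. We say that a first order operator on a Euclidean or Hermitian vector bundle is of Dirac type if it is formally self-adjoint and its principal symbol at $\xi$ is $|\xi|_g$ times an isometry. B\"ar \cite{B1,B2} showed that zero sets of eigensections have locally finite $\hcal^{n-2}$ measure.

\begin{theo}\label{DIRAC}
Let $(M,g)$ be a closed connected real analytic Riemannian manifold of dimension $n\geq2$. Let $\dcal$ be an operator of Dirac type on $M$, with the bundle, its metric and the coefficients of $\dcal$ real analytic. Suppose that $\dcal F=\lambda F$ and $F\not\equiv0$. Put $N=1+|\lambda|$ and $\zcal=\{F=0\}$. Then for all $t,r>0$,
\begin{gather*}
\Vol\big\{x:\ |F(y)|>e^{t\,d(x,y)}|F(x)|\text{ for some }y\in M\big\}\leq CN^2t^{-2},\\
\Vol\{x:\ d(x,\zcal)<r\}\leq CN^2r^2,\qquad
\int_\zcal(\ord_xF)^2\,d\hcal^{n-2}\leq CN^2,
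\end{gather*}
where $C$ is independent of $F$ and $\lambda$.
\end{theo}

For Laplace eigenfunctions we obtain the tail of the doubling exponent at the wavelength scale, whose mean is closely tied to the nodal volume \cite{DF,NPS}.

\begin{cor}\label{EIG}
With $(M,g)$ as above, let $\Delta\phi=-\lambda^2\phi$, $\phi\not\equiv 0$, $\lambda\geq1$. The $r$-neighborhood of $\{\phi=0,\,d\phi=0\}$ has volume at most $C\lambda^2r^2$. Moreover, for all $K>0$,
$$\Vol\Big\{x:\ \sup_{B(x,2/\lambda)}|\phi|>e^K\sup_{B(x,1/\lambda)}|\phi|\Big\}\leq CK^{-2}.$$
\end{cor}

The exponents cannot be improved. For $u=\Re(x_1+ix_2)^{k+1}$ we have $N\asymp k$, and \eqref{CARTAN} fails on a tube of radius comparable to $k/t$ when $t\geq k$. For $n\geq3$ and $u=e^{\sqrt2kx_3}\cos kx_1\cos kx_2$, the $r$-neighborhood of the critical set itself has volume comparable to $k^2r^2$ when $r\leq1/k$. These are the examples used in \cite{FGJW}. Highest weight spherical harmonics show that $K^{-2}$ is the correct tail.

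Analyticity cannot be weakened to smoothness in Theorem \ref{DIRAC} or Corollary \ref{EIG}. According to \cite{OAI}, there is a smooth metric on $S^3$ with eigenfunctions $\phi$ whose nodal area is not $O(\lambda)$. The eigenfunction $\phi(x)\phi(y)$ on $S^3\times S^3$ is singular on the product of the nodal sets, whose measure is then not $O(\lambda^2)$.

\subsection{Outline of the proof of Theorem \ref{MAIN}}

We follow the scheme by which Zelditch \cite{Z}, building on \cite{DF,Lin}, bounded nodal sets of Steklov eigenfunctions. One continues the solution to a fixed complex neighborhood, where it has size $e^{CN}$. One then applies Jensen's formula on complexified real lines and integrates over the space of lines. Counting zeros in this way gives a bound that is linear in $N$, which is the right order in codimension one. To reach codimension two, we use the complex zeros on each line to factor $|F|^2$, and deduce a logarithmic inequality in which the linear terms cancel.

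Let $\acal_N$ be the class of holomorphic maps $F$ from the complex ball $B^\C_{25}\subset\C^n$ to some $\C^m$ that are real on $B_{25}$ and satisfy
$$|F|\leq1\ \text{ on }B^\C_{25},\qquad\sup_{B_1}|F|\geq e^{-N}.$$
We call $F$ {\it zero-free} if it has no real zeros. We write $\partial_\theta=\sum\theta^j\partial_j$.

\begin{prop}\label{SZEGO}
Let $F\in\acal_N$ be zero-free and let $0\leq\chi\in C_c^\infty(B_2)$. Then for every $\theta\in\R^n$,
$$\int\chi\,\log\frac{|F+\partial_\theta F|\,|F-\partial_\theta F|}{|F|^2}\,dx\leq C_n\|\chi\|_{C^4}\,N^2|\theta|^2 .$$
\end{prop}

No equation is assumed here. The proposition is a local, vector-valued relative of the Bernstein--Szeg\H{o} inequality for the Mahler measure of a trigonometric polynomial \cite{BS,Ar}.

To see why it is useful, let $F$ be the gradient of the plane wave $e^{kx_1}\cos kx_2$. Then $|F+\partial_\theta F|/|F|=|1+k(\theta^1+i\theta^2)|$. By Jensen's formula, now in the variable $\theta$, the logarithm of this quantity has mean $\log^+k\rho$ over a circle of radius $\rho$. The mean is nonnegative, and it is positive exactly when $k>1/\rho$. If $F$ had the first jet of a plane wave at every point, the weak $L^2$ bound would follow at once.

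The distance from a plane wave is controlled by the second singular value of the differential of $F/|F|$. The main estimate of \cite{FGJW} bounds this singular value in $L^2$, and we prove the version we need by their argument (Lemma \ref{SIGMA}). Used directly, it would lose a logarithm. We avoid the loss by writing the leading error as a truncated Laplacian of $\log|F|$ and integrating by parts. The derivative of the truncation is controlled by applying the same $L^2$ bound to the prolonged map $(F,\rho\nabla F)$.

The outcome is the following local result. Let $g$ be a smooth metric near $\overline B_2$. Let $\gamma^j(x):\R^m\to\R^{m'}$ be smooth matrices there such that $\gamma(\xi)=\sum\xi_j\gamma^j$ satisfies
\begin{equation}\label{CLIFF}
|\gamma(\xi)v|=|\xi|_g\,|v|\qquad(\xi\in\R^n,\ v\in\R^m).
\end{equation}

\begin{theo}\label{LOCAL}
Let $F\in\acal_N$ satisfy $|\partial_jF|\leq1$ on $B^\C_{25}$ for all $j$, and
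\begin{equation}\label{SYS}
\sum\gamma^j\partial_jF=VF\quad\text{in }B_2,
\end{equation}
where $\|V\|_{C^2(B_2)}\leq N$. Then, for $x\in B_{1/8}$ outside a set of volume at most $CN^2t^{-2}$, inequality \eqref{CARTAN} holds for all $y\in B_{1/8}(x)$. The constant depends only on $g$ and $\gamma$.
\end{theo}

\begin{rem}
For zero-free $F$ we write $F=e^fS$ on the real domain, with $f=\log|F|$ and $|S|=1$. The norms $|df|$, $|dS|$, $|dF|$ are Hilbert--Schmidt norms with respect to $g$. The Fourier multipliers $|\xi|$ and $|\theta\cdot\xi|$ are denoted by $|D|$ and $|D_\theta|$. Constants $c,C>0$ never depend on $F$, $V$, $N$ or $t$, and always $N\geq1$.
\end{rem}

\section{Analytic continuation along lines}

\subsection{Continuation to a complex neighborhood}

We need only a crude form of the growth estimate in \cite{Z}. It follows from the interior analyticity estimates of Morrey and Nirenberg \cite{MN}, which we use in the following form.

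\begin{lem}\label{EXT}
Consider a linear elliptic equation or square elliptic system with real analytic coefficients in an open set $\Omega\subset\R^n$, and let $K\subset\Omega$ be compact. There are a complex neighborhood $\Omega'$ of $K$ and a constant $C$ such that every bounded solution $v$ of the homogeneous equation extends holomorphically to $\Omega'$, with $\sup_{\Omega'}|v|\leq C\sup_\Omega|v|$.
\end{lem}

\subsection{Factorization on one line}

We write $z=s+i\tau$ and $D^+=\{|z|\leq10,\ \tau\geq0\}$. The next lemma rests on a local Fej\'er--Riesz factorization. The comparison argument for (b), and the bound on $|S'|$ that results from (b) and (c), are taken from \cite{FGJW}.

\begin{lem}\label{LINE}
Let $F:\{|z|<20\}\to\C^m$ be holomorphic, with $|F|\leq1$, and real and nonzero on the real axis. Suppose that $\max_{[-1,1]}|F|\geq e^{-A}$, where $A\geq1$. Then $\|f\|_{L^p(-8,8)}\leq C_pA$ for $p<\infty$. Moreover there is a function $w$, holomorphic near $D^+$, such that:
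\begin{itemize}
\item[(a)] $\Re w\geq A$ and $|w|\leq CA/\tau$ on $D^+$;
\item[(b)] $\Im w=f'$ and $\Re w\geq|S'|$ on $[-2,2]$;
\item[(c)] $\Re w\leq CA-|D|(\chi_1f)$ on $[-2,2]$, whenever $\chi_1\in C_c^\infty(-8,8)$ satisfies $0\leq\chi_1\leq1$ and $\chi_1=1$ on $[-4,4]$.
\end{itemize}
The constant $C$ is absolute.
\end{lem}

\begin{proof}
The holomorphic function $Q=\sum F_k^2$ is bounded by $1$ and positive on the real axis, and $Q(s_0)\geq e^{-2A}$ for some $s_0\in[-1,1]$. By Jensen's formula it has at most $CA$ zeros in $|z|<12$. They form pairs $z_j,\bar z_j$ with $\Im z_j>0$. In this disc,
$$Q=e^{2h}\prod_j(z-z_j)(z-\bar z_j),$$
where $h$ is holomorphic and real on the real axis. The maximum principle on $|z|\leq13$, applied to $Q$ divided by the product, gives $\Re h\leq0$. Also $h(s_0)\geq-CA$. Harnack's inequality then gives $|\Re h|+|h'|\leq CA$ for $|z|\leq10$.

Put $R=e^h\prod_j(z-\bar z_j)$. This function has no zeros in $D^+$, and $|R|=|F|$ on the real axis. Since $\log|R|=\Re h+\sum\log|z-\bar z_j|$, we obtain the $L^p$ bound for $f$, and also
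\begin{equation}\label{L1R}
\|\log|R|\,\|_{L^1(D^+)}\leq CA .
\end{equation}
Let
$$w_0=\frac{iR'}{R}=ih'+\sum_j\frac{i}{z-\bar z_j}.$$
On $D^+$ each term of the sum has positive real part and modulus at most $1/\tau$. Hence $\Re w_0\geq-CA$ and $|w_0|\leq CA/\tau$. On the real axis $\Im w_0=f'$ and $\Re w_0=\partial_\tau\log|R|$.

We claim that $|S'(s)|\leq\Re w_0(s)+CA$ for $|s|\leq2$. We may assume that $S'(s)\neq0$. Then $T=S'(s)/|S'(s)|$ is a unit vector orthogonal to $S(s)$. Define $\psi(z)=F(z)\cdot(S(s)-iT)$, using the bilinear product. On the real axis $|\psi|\leq|F|$, with equality at $s$. Since $\psi'(s)/\psi(s)=f'(s)-i|S'(s)|$, we have $\partial_\tau\log|\psi|(s)=|S'(s)|$.

The function $\log^+|\psi/R|$ on $D^+$ vanishes on the real axis, so its extension by zero is subharmonic in $|z|<10$. By \eqref{L1R} its $L^1$ norm is at most $CA$, and so it is at most $CA$ for $|z|\leq5$. Comparison with the harmonic measure of the upper semicircle of radius $5$ gives $\log|\psi/R|(s+i\tau)\leq CA\tau$ for small $\tau>0$. Both sides vanish at $\tau=0$, and differentiating there proves the claim. Thus $w=w_0+C_0A$ satisfies (a) and (b) if $C_0$ is large.

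Finally, let $U$ be the Poisson integral of $\chi_1f$. The harmonic function $\log|R|-U$ vanishes on $[-4,4]$ and has norm at most $CA$ in $L^1(D^+)$. By odd reflection, its gradient is at most $CA$ on $[-2,2]$. Since $\partial_\tau U=-|D|(\chi_1f)$ on the real axis, (c) follows.
\end{proof}

\subsection{Integration over the space of lines}

\begin{lem}\label{LOGINT}
If $F\in\acal_N$, then $\|\log|F|\,\|_{L^p(B_7)}\leq C_pN$ for $p<\infty$.
\end{lem}

\begin{proof}
Suppose first that $F$ is zero-free. Choose $x_0\in\overline B_1$ with $|F(x_0)|\geq e^{-N}$. Apply Lemma \ref{LINE} with $A=N$ on each line through $x_0$, and integrate in polar coordinates. In general, apply this to $(F,\epsilon)/\sqrt{1+\epsilon^2}\in\acal_N$ and use Fatou's lemma.
\end{proof}

Let $F\in\acal_N$ be zero-free. A line $\ell$ meeting $B_2$ has the form $y+\R\omega$ with $|\omega|=1$, $y\perp\omega$ and $|y|<2$. Lemma \ref{LINE} applies to $z\mapsto F(y+z\omega)$ with
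$$A(\ell)=1+\int_{-1}^1|f(y+s\omega)|\,ds .$$
For fixed $\omega$, and for fixed $x\in B_2$ respectively, we have
\begin{equation}\label{AVG}
\int_{y\perp\omega,\ |y|<2}A(y+\R\omega)^2\,dy\leq CN^2,
\qquad
\int_{|\omega|=1}A(x+\R\omega)\,d\omega\leq CN .
\end{equation}
The first bound is Lemma \ref{LOGINT} with $p=2$. The second integral is at most $C+C\int_{B_5}|f(y)||x-y|^{1-n}dy$, and for it we use $p=n+1$.

Fix $\chi_1\in C_c^\infty(B_7)$ with $0\leq\chi_1\leq1$ and $\chi_1=1$ on $B_6$, and put $f_1=\chi_1f$. By parts (b) and (c) of Lemma \ref{LINE},
\begin{equation}\label{HOPF}
0\leq|\partial_\theta S(x)|\leq C|\theta|\,A(x+\R\theta)-|D_\theta|f_1(x)
\qquad(x\in B_2,\ \theta\neq0).
\end{equation}

\section{A logarithmic inequality: proof of Proposition \ref{SZEGO}}

Write $\theta=\rho\omega$ with $|\omega|=1$ and $\rho>0$. We first work on a single line in the direction $\omega$, with $A$ and $w$ as above.

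Choose $\vartheta\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and set
$$\tilde\chi(s+i\tau)=\vartheta(\tau)\sum_{k=0}^3\chi^{(k)}(s)\frac{(i\tau)^k}{k!}.$$
Then $|\bar\partial\tilde\chi|\leq C\|\chi\|_{C^4}\tau^3$ for $\tau\geq 0$. By Stokes' theorem, every $\Phi$ holomorphic near $D^+$ satisfies
\begin{equation}\label{STOKES}
\Big|\int\chi\Phi\,ds\Big|\leq C\|\chi\|_{C^4}\sup_{D^+}\tau^3|\Phi| .
\end{equation}

Since $S'\perp S$, Lemma \ref{LINE}(b) gives
$$\frac{|F\pm\rho F'|^2}{|F|^2}=(1\pm\rho f')^2+\rho^2|S'|^2\leq|1\mp i\rho w|^2$$
on $[-2,2]$. So the logarithm in Proposition \ref{SZEGO} is at most $\Re\Phi$, where
$$\Phi=\log(1+\rho^2w^2).$$
The principal branch is holomorphic near $D^+$, because $\Re w>0$.

We have the elementary inequality
$$|\log(1+\zeta^2)|\leq C|\zeta|^3/\Re\zeta\qquad(\Re\zeta>0).$$
Indeed, for $|\zeta|\leq1/2$ the left side is at most $C|\zeta|^2$. For $|\zeta|\geq1/2$ we use $|1+\zeta^2|=|\zeta+i||\zeta-i|\geq\Re\zeta$, which bounds the left side by $\pi+|\zeta|^2+1/\Re\zeta$.

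Take $\zeta=\rho w$. By Lemma \ref{LINE}(a) we get $\tau^3|\Phi|\leq C\rho^2A^2$. By \eqref{STOKES}, the integral over our line is at most $C\|\chi\|_{C^4}\rho^2A^2$. Integration over the parallel lines, using \eqref{AVG}, proves the proposition. \qed

\medskip
The choice $\Phi=w$ in \eqref{STOKES} gives $\int\chi|S'|\,ds\leq C\|\chi\|_{C^4}A$ on each line. Hence
\begin{equation}\label{L1S}
\int\chi\,|\partial_jS|\,dx\leq C\|\chi\|_{C^4}N\qquad(1\leq j\leq n).
\end{equation}

\section{Dirac systems and plane waves}\label{PLANE}

In this section $F\in\acal_N$ is zero-free, $m\geq2$, and $F$ solves \eqref{SYS} with $\|V\|_{C^1(B_2)}\leq N$. We fix $\chi=\chi_0^2$, where $0\leq\chi_0\in C_c^\infty(B_2)$ and $\chi_0=1$ on $B_1$. Let $\sigma_1\geq\sigma_2\geq\dots\geq\sigma_n\geq 0$ be the singular values of $dS$ with respect to $g$, and put
$$a=\frac{|dF|}{|F|}=\big(|df|^2+|dS|^2\big)^{1/2},\qquad\delta=\sigma_2+N .$$
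At a point $x$, the symbol $\E$ denotes expectation over the centered Gaussian vector $\theta\in\R^n$ with covariance $g^{ij}(x)$. In a $g$-orthonormal frame this is a standard Gaussian vector.

\subsection{Consequences of the equation}

Polarizing \eqref{CLIFF} gives
\begin{equation}\label{POL}
\gamma(\xi)v\cdot\gamma(\eta)v=\langle\xi,\eta\rangle_g|v|^2,\qquad
\gamma(\eta)v\cdot\gamma(\eta)v'=|\eta|_g^2\,v\cdot v',
\end{equation}
and $(\gamma^i)^{\top}\gamma^j+(\gamma^j)^{\top}\gamma^i=2g^{ij}I$. Dividing \eqref{SYS} by $|F|$ gives
\begin{equation}\label{SYS2}
\gamma(df)S+\sum\gamma^j\partial_jS=VS .
\end{equation}
Thus $|df|\leq C(|dS|+N)$. By \eqref{L1S}, applied with a larger cutoff,
\begin{equation}\label{L1A}
\int_{\operatorname{supp}\chi}a\,dx\leq CN .
\end{equation}
Applying $\sum(\gamma^i)^{\top}\partial_i$ to \eqref{SYS} gives
\begin{equation}\label{SECOND}
\Big|\sum g^{ij}\partial_i\partial_jF\Big|\leq CN(|dF|+|F|).
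\end{equation}
Now $S\cdot\partial_i\partial_jF/|F|=\partial_i\partial_jf+\partial_if\,\partial_jf-\partial_iS\cdot\partial_jS$. Therefore
\begin{equation}\label{BOCHNER}
|dS|^2-|df|^2=\sum g^{ij}\partial_i\partial_jf+O\big(N(1+a)\big).
\end{equation}

\subsection{The second singular value}

For harmonic gradients, the next lemma and the strategy of its proof are due to \cite{FGJW}.

\begin{lem}\label{SIGMA}
$\int\chi\,\delta^2\,dx\leq CN^2$.
\end{lem}

\begin{proof}
Let $J=\sqrt{\pi/2}\;\E|\partial_\theta S|$. We first check that
\begin{equation}\label{GAIN}
J^2\geq|dS|^2+c\,\sigma_2^2 .
\end{equation}
By homogeneity we may assume that $\sum\sigma_j^2=1$. In a suitable orthonormal frame, $X=|\partial_\theta S|$ equals $(\sum\sigma_j^2\theta_j^2)^{1/2}$. The variable $Y=\sum\sigma_j^2|\theta_j|$ has mean $\sqrt{2/\pi}$, and
$$X^2-Y^2=\sum_{i<j}\sigma_i^2\sigma_j^2(|\theta_i|-|\theta_j|)^2\geq\frac{\sigma_2^2}{n}(|\theta_1|-|\theta_2|)^2 .$$
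As $X+Y\leq2|\theta|$, we get $\E X\geq\E Y+c\sigma_2^2$, which implies \eqref{GAIN}.

Let $\Theta(x)$ be the positive square root of $(g^{ij}(x))$. Let $\vartheta(\xi)$ be smooth and even, equal to $0$ near the origin and to $1$ for $|\xi|\geq1$. Define real symbols
$$p_0=\chi_0(x)\vartheta(\xi)|\xi|_g,\qquad p_k=\chi_0(x)(\Theta\xi)_k\quad(1\leq k\leq n),$$
and let $P_k=p_k(x,D)$. We take the expectation of \eqref{HOPF}, using \eqref{AVG} and the identity $\sqrt{\pi/2}\;\E|\theta\cdot\xi|=|\xi|_g$. Inserting the factor $\vartheta$ changes the result pointwise by at most $C\|f_1\|_{L^1}\leq CN$. Hence
$$0\leq\chi_0J\leq CN\chi_0-P_0f_1 .$$
We square and integrate. Since $\|f_1\|_{L^2}\leq CN$ and $P_0^*\chi_0\in L^2$, we obtain
$$\int\chi J^2\leq CN^2+\|P_0f_1\|_{L^2}^2 .$$

By the formulas for adjoints and products \cite[\S18.1]{Ho}, the symbol of $P_k^*P_k$ is
$$p_k^2+\frac1{2i}\sum_j\partial_{x_j}\partial_{\xi_j}(p_k^2)$$
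modulo symbols of order zero. Since $p_0^2=\sum_{k\geq1}p_k^2$ for $|\xi|\geq1$, the operator $P_0^*P_0-\sum_{k\geq1}P_k^*P_k$ has order zero and is bounded on $L^2$. It follows that
$$\int\chi J^2\leq CN^2+\int\chi|df|^2 .$$
On the other hand, integrate \eqref{BOCHNER} against $\chi$ and move both derivatives off $f$. By \eqref{L1A} and Lemma \ref{LOGINT}, this gives $\int\chi|df|^2\leq\int\chi|dS|^2+CN^2$. The lemma now follows from \eqref{GAIN}.
\end{proof}

\subsection{Approximation by plane waves}

\begin{lem}\label{JET}
At each point of $B_2$ there are a unit vector $T\perp S$ and $g$-orthogonal covectors $\xi,\eta$ of equal length such that
\begin{equation}\label{WAVE}
\Big|\frac{dF}{|F|}-S\otimes\xi-T\otimes\eta\Big|\leq C\delta .
\end{equation}
Suppose in addition that $F=(F_1,F_2)$ and that $\gamma=\gamma_1\oplus\gamma_2$ is block diagonal. Then $\beta=|F_1|^2/|F|^2$ satisfies $|d\beta|\leq C\delta$.
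\end{lem}

\begin{proof}
The range of $dS$ is orthogonal to $S$. The singular value decomposition therefore gives $dS=T\otimes\eta+O(\sigma_2)$ with a unit vector $T\perp S$. By \eqref{SYS2},
$$\gamma(df)S+\gamma(\eta)T=O(\delta).$$
Comparing lengths gives $|df|=|\eta|+O(\delta)$. Taking the product with $\gamma(\eta)S$ and using \eqref{POL} gives $\langle df,\eta\rangle_g=O(\delta|\eta|)$. So there is $\xi\perp\eta$ with $|\xi|=|\eta|$ and $df=\xi+O(\delta)$. Since $dF/|F|=S\otimes df+dS$, this proves \eqref{WAVE}.

For the second assertion write $S=(S_1,S_2)$ and $T=(T_1,T_2)$. Then $\beta=|S_1|^2$, so
$$d\beta=2(S_1\cdot T_1)\eta+O(\sigma_2).$$
The first block of the equation reads $\gamma_1(\xi)S_1+\gamma_1(\eta)T_1=O(\delta)$. Take its product with $\gamma_1(\eta)S_1$. The first term drops out because $\xi\perp\eta$, and we are left with $|\eta|^2|S_1\cdot T_1|\leq C\delta|\eta|$.
\end{proof}

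\subsection{Jensen's formula near a plane wave}

The next lemma concerns a single point, so we use standard inner products and a standard Gaussian $\theta$. Fix a unit vector $S\in\R^m$. For a linear map $H:\R^n\to\R^m$ put
$$\Psi(H)=\E\log|S+H\theta|,\qquad q(H)=\tfrac12|H|^2-|H^{\top}S|^2 .$$

\begin{lem}\label{JENSEN}
Let $H_0=S\otimes\xi+T\otimes\eta$, where $T\perp S$ is a unit vector and $\xi,\eta$ are orthogonal and of equal length. Put $\mu=|H|$ and $\epsilon=|H-H_0|$. Let $L>1$, and let $\kappa\in[0,1]$ be a number that equals $1$ if $\mu\leq1$ and equals $0$ if $\mu\geq L$. Then
$$\Psi(H)\geq c\,\mathbf 1_{\{\mu>1\}}+\kappa\,q(H)-C\epsilon\min(1,\mu^2)-C\epsilon^2,$$
where $c,C>0$ depend only on $n$ and $L$.
\end{lem}

\begin{proof}
Let $l=|\xi|=|\eta|$. Then $q(H_0)=0$. By Jensen's formula,
\begin{equation}\label{J0}
\Psi(H_0)=\E\log|1+l(\theta_1+i\theta_2)|=\E\log^+\big(l|\theta_1+i\theta_2|\big).
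\end{equation}
This is nonnegative, and it is at least some $c>0$ when $l\geq1/2$.

Suppose first that $\epsilon\geq l/2$, so that $\mu\leq4\epsilon$. With $s=|H^{\top}S|\leq\mu$, projection onto $S$ gives
$$\Psi(H)\geq\tfrac12\E\log|1-s^2\theta_1^2|\geq-Cs^2 .$$
For the last step, use $\log(1-v^2)\geq-2v^2$ for $|v|\leq1/2$. On $1/2\leq|v|\leq\sqrt2$ the logarithm is integrable and the density of $s\theta_1$ is at most $Cs^2$. For larger $|v|$ the logarithm is positive. Since $\mathbf 1_{\{\mu>1\}}+|q(H)|\leq C\mu^2$, the lemma holds in this case.

Now suppose that $\epsilon<l/2$. Let $H_s=H_0+s(H-H_0)$ for $0\leq s\leq1$. Each $H_s$ has two singular values at least $l/2$, and $l/2\leq|H_s|\leq2l$. We claim that
\begin{equation}\label{INV}
\E\,\frac{1+|\theta|^3}{|S+H_s\theta|}\leq C .
\end{equation}
Only the region $|S+H_s\theta|<1/2$ matters, and there $|\theta|>1/(4l)$. On each plane parallel to the first two singular directions, the Lebesgue integral of $|S+H_s\theta|^{-1}$ over this region is at most $Cl^{-2}$. The region therefore contributes at most $Cl^{-2}e^{-c/l^2}\leq C$, which proves the claim.

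By \eqref{INV} and Fubini's theorem, $\Psi(H_s)$ is absolutely continuous in $s$, with
$$\frac d{ds}\Psi(H_s)=\E\,\frac{(S+H_s\theta)\cdot(H-H_0)\theta}{|S+H_s\theta|^2}=O(\epsilon).$$
If $\mu>1$, then $l\geq1/2$, and so $\Psi(H)\geq c-C\epsilon$. Moreover $\kappa|q(H)|=\kappa|q(H)-q(H_0)|\leq C\epsilon$. This proves the lemma when $\mu>1$.

If $\mu\leq1$, we insert $v=H_s\theta$ into the expansion
$$\frac{S+v}{|S+v|^2}=S+v-2(S\cdot v)S+O\big(|v|^2(1+|S+v|^{-1})\big),$$
which is valid for all $v\neq-S$. In the formula for $\frac{d}{ds}\Psi(H_s)$, the constant term contributes zero and the linear terms contribute exactly $\frac d{ds}q(H_s)$. By \eqref{INV}, the remainder contributes $O(\epsilon\mu^2)$. Hence $\Psi(H)\geq\Psi(H_0)+q(H)-C\epsilon\mu^2$, and \eqref{J0} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{MAIN}}

We first prove Theorem \ref{LOCAL}. Fix a unit vector $v_0\in\R^m$. The map $(F,\epsilon v_0)/\sqrt{1+\epsilon^2}$ satisfies the hypotheses of that theorem with $\gamma\oplus\gamma$ and $V\oplus0$. If \eqref{CARTAN} fails for $F$ at a pair $(x,y)$, then it fails for this map for all small $\epsilon$. By Fatou's lemma we may therefore assume that $F$ is zero-free and $m\geq2$. We keep the notation of \S\ref{PLANE}.

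\subsection{The weak type estimate}

\begin{lem}\label{WEAK}
$\Vol\{x\in B_1:a(x)>t\}\leq CN^2t^{-2}$ for all $t>0$.
\end{lem}

\begin{proof}
Put
$$\nu(t)=\int_{\{a>t\}}\chi\,dx,\qquad W(t)=\sup_{0<s\leq t}s^2\nu(s).$$
The function $W$ is finite and nondecreasing, and $W(1)\leq C$. Let $t\geq1$ and set
$$\rho=1/t,\qquad H=\rho\,dF/|F|,\qquad\mu=|H|=\rho a .$$
At each point we form $\Psi(H)$ and $q(H)$ using the vector $S$ and a $g$-orthonormal frame. Thus
$$\Psi(H)=\E\log\frac{|F+\rho\partial_\theta F|}{|F|},\qquad q(H)=\frac{\rho^2}2\big(|dS|^2-|df|^2\big).$$

Let $\varpi(x,\theta)$ be the Gaussian density. It is even in $\theta$, and $\|\chi\,\varpi(\cdot,\theta)\|_{C^4}\leq Ce^{-c|\theta|^2}$. Apply Proposition \ref{SZEGO} with this test function and the vector $\rho\theta$, and integrate in $\theta$. The order of integration may be changed because the positive part of the integrand is integrable. We obtain
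\begin{equation}\label{UPPER}
\int\chi\,\Psi(H)\,dx\leq C\rho^2N^2 .
\end{equation}

Next we construct the truncation. The map $\tilde F=(F,\rho\partial_1F,\dots,\rho\partial_nF)$ is zero-free, and $\tilde F/\sqrt{n+1}\in\acal_{CN}$. Differentiating \eqref{SYS} gives
$$\sum_j\gamma^j\partial_j(\rho\partial_kF)=V(\rho\partial_kF)+\rho(\partial_kV)F-\sum_j(\partial_k\gamma^j)(\rho\partial_jF).$$
So $\tilde F$ solves a system with symbol $\gamma\oplus\dots\oplus\gamma$, whose potential has $C^1$ norm at most $CN$ uniformly in $\rho\leq1$. Lemmas \ref{SIGMA} and \ref{JET}, applied to $\tilde F$, show that
\begin{equation}\label{BETA}
\int\chi\,|d\beta|^2dx\leq CN^2,\qquad\beta=|F|^2/|\tilde F|^2 .
\end{equation}

There is $K\geq1$, depending only on $g$, such that $K^{-2}\mu^2\leq\beta^{-1}-1\leq K^2\mu^2$. Let $\kappa$ be a fixed smooth function of $\beta$ with values in $[0,1]$, equal to $1$ when $\beta^{-1}-1\leq K^2$ and to $0$ when $\beta^{-1}-1\geq4K^2$. Then $\kappa=1$ where $\mu\leq1$, and $\kappa=0$ where $\mu\geq L:=2K^2$. Since $d\kappa$ is supported where $1\leq\mu\leq L$,
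$$\rho\,|d\kappa|\,|df|\leq C|d\beta|\min(1,\mu^2).$$
We multiply \eqref{BOCHNER} by $\rho^2\chi\kappa/2$ and integrate by parts once. By \eqref{L1A}, all terms in which $\kappa$ is not differentiated are $O(\rho^2N^2)$. Hence
\begin{equation}\label{PARTS}
\Big|\int\chi\kappa\,q(H)\,dx\Big|\leq C\rho^2N^2+C\rho\int\chi\,|d\beta|\min(1,\mu^2)\,dx .
\end{equation}

By \eqref{WAVE}, Lemma \ref{JENSEN} applies at every point with $\epsilon\leq C\rho\delta$. We integrate its conclusion against $\chi$, and use \eqref{UPPER}, \eqref{PARTS} and Lemma \ref{SIGMA}. The result is
$$c\,\nu(t)\leq C\rho^2N^2+C\rho\int\chi\,(\delta+|d\beta|)\min(1,\mu^2)\,dx .$$
Moreover,
$$\int\chi\min(1,\mu^4)\,dx=\frac4{t^4}\int_0^ts^3\nu(s)\,ds\leq2\rho^2W(t).$$
The Cauchy--Schwarz inequality, Lemma \ref{SIGMA} and \eqref{BETA} now give
$$t^2\nu(t)\leq CN^2+CN\,W(t)^{1/2}\qquad(t\geq1).$$
Taking suprema, we find that $W(t)\leq CN^2+CNW(t)^{1/2}$. As $W(t)$ is finite, $W(t)\leq CN^2$.
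\end{proof}

\subsection{Proof of Theorem \ref{LOCAL}}

Averaging \eqref{HOPF} over the Euclidean unit sphere gives $|D|f_1\leq CN$ on $B_2$. Choose $\chi_2\in C_c^\infty(B_1)$ equal to $1$ on $B_{3/4}$, and put $f_2=\chi_2f$ and $G=|D|f_2$. The function $f_1-f_2$ vanishes on $B_{3/4}$ and has $L^1$ norm at most $CN$. Hence
$$G\leq CN\quad\text{on }B_{1/2}.$$
By Lemmas \ref{WEAK} and \ref{LOGINT}, $\|\nabla f_2\|_{L^{2,\infty}}\leq CN$. The Riesz transforms and the Hardy--Littlewood maximal operator $\mcal$ are bounded on $L^{2,\infty}(\R^n)$, by interpolation. So $G$, $\mcal G$ and $\mcal\nabla f_2$ all have norm at most $CN$ in this space.

Let $x\in B_{1/8}$ and $0<r=|x-y|<1/8$. We use the identity
$$f_2=e^{-r|D|}f_2+\int_0^re^{-s|D|}G\,ds$$
and three bounds for its terms. First, $|\nabla e^{-r|D|}f_2|\leq C\mcal\nabla f_2(x)$ on $B_r(x)$. Second, $|e^{-s|D|}G(x)|\leq C\mcal G(x)$. Third, $e^{-s|D|}G(y)\leq CN$ for $s\leq r$. For the third bound we use $G\leq CN$ on $B_{1/2}$. Outside $B_{1/2}$, the Poisson kernel centered at $y\in B_{1/4}$ is at most $C(1+|\cdot|)^{-n-1}$, and we use the weak $L^2$ bound on $G$. Together these give
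$$f(y)-f(x)\leq C|x-y|\,\big(N+\mcal\nabla f_2(x)+\mcal G(x)\big).$$

We may assume that $t\geq8N$, since otherwise the theorem is trivial. We have shown that, for $x\in B_{1/8}$ outside a set of volume $CN^2t^{-2}$,
\begin{equation}\label{ONESIDE}
|F(y)|\leq e^{t|x-y|}|F(x)|\qquad(y\in B_{1/8}(x)).
\end{equation}
For such $x$ we have $|F|\leq e|F(x)|$ on $B_{1/t}(x)$. After this ball is rescaled to unit size, the lower order terms in \eqref{SECOND} have bounded coefficients. Interior elliptic estimates then give $|dF|\leq Ct|F(x)|$ on $B_{1/(2t)}(x)$. This proves \eqref{CARTAN}, with $Ct$ in place of $t$, when $t|x-y|<1/2$. When $t|x-y|\geq1/2$ the same conclusion follows from \eqref{ONESIDE} and the triangle inequality. Replacing $t$ by $t/C$ completes the proof. \qed

\subsection{Second order equations}\label{SECORD}

We now prove Theorem \ref{MAIN}, and may assume that $t\geq1$. Let $\Theta$ be the positive square root of $(g^{ij})$, which is real analytic. Put $X_k=\sum_j\Theta_{kj}\partial_j$ and $v=\Theta\nabla u$. By \eqref{EQ}, the functions
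$$X_ku,\qquad X_kv_l-X_lv_k,\qquad\sum_kX_kv_k$$
are linear combinations of $u$ and the $v_k$ with analytic coefficients. Thus $\hat F=(u,v)$ solves a system \eqref{SYS}, with
$$\gamma(\xi)(u,v)=\big(u\,\Theta\xi,\ \Theta\xi\wedge v,\ \Theta\xi\cdot v\big).$$
This symbol satisfies \eqref{CLIFF}. In the case $F=\nabla u$, where $b^0=0$, we omit the first components, take $\hat F=v$, and subtract $u(0)$ from $u$.

By Lemma \ref{EXT} and the Cauchy estimates, $\hat F$ and its first derivatives are bounded by $C\sup_{B_2}|F|$ in a fixed complex neighborhood $\Omega'$ of $\overline B_1$. We normalize $u$ so that this bound equals $1$. Fix a small $r_0$ such that the complex balls of radius $25r_0$ centered in $\overline B_1$ lie in $\Omega'$, and consider the maps
$$x\mapsto\hat F(x_0+r_0x),\qquad x_0\in\overline B_1 .$$
By \eqref{DOUB}, one of them belongs to $\acal_{CN}$. If the map centered at $x_0$ belongs to $\acal_{N'}$, then Lemma \ref{LOGINT} shows that those centered within $r_0$ of $x_0$ belong to $\acal_{CN'}$. After a bounded number of steps, all of them belong to $\acal_{CN}$.

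Cover $B_1$ by finitely many balls $B_{r_0/8}(x_0)$. By Theorem \ref{LOCAL}, for $x$ outside a set of volume $CN^2t^{-2}$, the map $\hat F$ satisfies \eqref{CARTAN} whenever $|x-y|<r_0/8$. By Lemma \ref{LOGINT} and Chebyshev's inequality, $|\hat F(x)|\geq e^{-t}$ outside another set of volume $CN^2t^{-2}$. This gives \eqref{CARTAN}, with $Ct$ in place of $t$, for all remaining $y\in B_2$. Finally, $F$ is obtained from $\hat F$ by a Lipschitz matrix with bounded inverse. Hence
$$|F(y)-F(x)|\leq C|\hat F(y)-\hat F(x)|+C|x-y||\hat F(x)|\leq\big(e^{C't|x-y|}-1\big)|F(x)| .$$
Replacing $t$ by $t/C'$ proves the first assertion of Theorem \ref{MAIN}.

If $x\in B_1\setminus\ecal_t$, then $F(x)\neq0$. Since $e^{\epsilon/2}-1<\epsilon$, we have $\zcal_{r,\epsilon}\subset\ecal_t$ for $t=\epsilon/(2r)$. This is the first bound in \eqref{VOL}.

In particular the real analytic set $\zcal$ has dimension at most $n-2$. Up to an $\hcal^{n-2}$-null set, it is therefore a countable disjoint union of analytic submanifolds of dimension $n-2$. Let $K$ be a finite union of compact subsets of these submanifolds. For almost every pair consisting of a point $x\in K$ and a normal vector $\zeta$ at $x$, the map $F$ does not vanish identically near $x$ on $x+\R\zeta$. Its vanishing order along this line is some $k\geq\ord_xF$. With $\omega=\zeta/|\zeta|$, we have
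$$\frac{|\partial_\omega F|}{t|F|}(x+\zeta/t)\longrightarrow\frac k{|\zeta|}\qquad(t\to\infty).$$
Inequality \eqref{CARTAN} at a point implies $|\partial_\omega F|\leq t|F|$ there. So $x+\zeta/t\in\ecal_t$ for all large $t$, provided that $|\zeta|<\ord_xF$. Fatou's lemma in tubular coordinates gives
$$\pi\int_K(\ord_xF)^2\,d\hcal^{n-2}\leq\liminf_{t\to\infty}t^2\Vol(\ecal_t)\leq CN^2 .$$
Taking the supremum over $K$ completes the proof of Theorem \ref{MAIN}. \qed

\subsection{Proof of Theorem \ref{DIRAC} and Corollary \ref{EIG}}

We regard a Hermitian bundle as a Euclidean bundle of twice the rank. Cover $M$ by finitely many analytic charts with analytic orthonormal frames. In each of them, $\dcal F=\lambda F$ is a system \eqref{SYS} with $\|V\|_{C^2}\leq CN$.

The section $e^{\lambda s}F(x)$ on $\R\times M$ is annihilated by $\partial_s-\dcal$. This operator does not depend on $\lambda$, and it is elliptic because the symbol of $\dcal$ is Hermitian and invertible. By Lemma \ref{EXT}, $F$ and its first derivatives extend to fixed complex neighborhoods of slightly smaller charts, where they are bounded by $e^{CN}\sup_M|F|$.

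Since $M$ is connected, the chain of balls argument of \S\ref{SECORD} applies. After one normalization of $F$, all its rescaled local representatives belong to $\acal_{CN}$. Theorem \ref{LOCAL} gives \eqref{CARTAN} in each chart outside a set of volume $CN^2t^{-2}$, and Lemma \ref{LOGINT} handles distant points $y$. The frames are orthonormal, so this proves the first estimate of Theorem \ref{DIRAC}. The other two follow from \eqref{CARTAN} in the charts, exactly as \eqref{VOL} did.

For Corollary \ref{EIG}, take $\dcal=d+d^*$ on differential forms and $F=\lambda\phi+d\phi$. Then $\dcal F=\lambda F$, and the zero set of $F$ is $\{\phi=0,\,d\phi=0\}$. This gives the first assertion. Outside a set of volume $C\lambda^2t^{-2}$, Theorem \ref{DIRAC} and the interior gradient estimate give
$$\lambda\sup_{B(x,2/\lambda)}|\phi|\leq e^{2t/\lambda}|F(x)|\leq C_1e^{2t/\lambda}\,\lambda\sup_{B(x,1/\lambda)}|\phi| .$$
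For $K\geq2\log C_1$ we choose $t=K\lambda/4$. For smaller $K$ the bound is trivial. \qed

\end{document}
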